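\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Lie homotopy types and Haefliger's realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which pseudogroups occur as holonomy pseudogroups of foliations
on closed manifolds. We prove that they are exactly those which come from
compact \'etale Kan simplicial manifolds. Haefliger's compact generation
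is the first level of this compactness condition. We show that no finite
number of levels is enough, even for dense subgroups of Lie groups. In
particular, Haefliger's realization question has a negative answer for
Lie and for Riemannian pseudogroups.
\end{abstract}

\tableofcontents

\section{Introduction}

The transverse geometry of a foliation is recorded by its holonomy
pseudogroup. A pseudogroup $\cH$ of local diffeomorphisms of a manifold
$T$ is called \emph{realizable} if it is equivalent to the holonomy
pseudogroup of a smooth foliation on a closed manifold. Haefliger
\cite{h85,h02} found that a realizable pseudogroup is \emph{compactly
generated}: some relatively compact open set $U\subset T$ meets every
orbit, and $\cH|_U$ is generated by finitely many elements, each of which
extends within $\cH$ to a neighborhood of the closure of its domain. He
asked whether the converse holds.

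The question comes from the study of Riemannian foliations, whose
building blocks are the Lie foliations. In that case $T$ is a connected
Lie group $G$, and $\cH$ is the \emph{Lie pseudogroup} generated by the
left translations by a countable subgroup $\Gamma$. One wants to know
which dense subgroups occur \cite{h84,gh85,gh88}. All finitely generated
ones do if $G$ is compact (by suspension) or nilpotent \cite{h84}. For
solvable $G$, Meigniez \cite{m97} realized those which contain a uniform
polycyclic subgroup. He also realized many pseudogroups of dimension one
\cite{m16}, and he constructed a compactly generated pseudogroup on the
line which is not realizable \cite{m10}. That example rests on the
dynamics of Reeb components and preserves no metric. To our knowledge,
Haefliger's question has remained open for Lie and for Riemannian
pseudogroups, and no necessary and sufficient condition has been known
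for general pseudogroups.

Our approach comes from Zhu's paper \cite{zhu}. There a stacky groupoid is
traded for a simplicial manifold satisfying the Kan conditions, called a
\emph{Lie homotopy type}, which can then be handled one simplex at a
time. A pseudogroup remembers only the leaves and their holonomy groups,
whereas a Lie homotopy type can remember the whole homotopy type of each
leaf. It turns out that compactness has to be imposed on this larger
object.

Recall that a simplicial manifold $X$ is a Lie homotopy type if the
restriction maps $X_k\to\hom(\Lambda[k,j],X)$ to the spaces of horns are
surjective submersions. We call a simplicial manifold \emph{\'etale} if
its structure maps are local diffeomorphisms. Then each edge defines a
germ of a diffeomorphism of $X_0$, from its initial to its final vertex.
These germs generate a pseudogroup $\Hol(X)$. We write $|X|$ for the
geometric realization of the underlying simplicial \emph{set} of $X$. It
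plays the role of the disjoint union of the leaves.

\begin{defi}\label{def:compact}
A \emph{window} in an \'etale simplicial manifold $X$ is a relatively
compact open subset $Y\subset\bigsqcup_kX_k$ which is closed under the
face maps. Let $|Y|$ be the CW complex which has one $k$-simplex for each
point of $Y_k$, glued by the face maps. We call $X$
\begin{itemize}
\item \emph{compact}, if $|Y|\to|X|$ is a weak homotopy equivalence for
some window $Y$;
\item \emph{$n$-compact}, if $|Y|\to|X|$ is $n$-connected for some
window $Y$.
\end{itemize}
A pseudogroup is $n$-compact if the nerve of its groupoid of germs
is.\footnote{Our manifolds are Hausdorff and second countable, except for
spaces of germs, sheaves and total spaces of principal groupoid bundles.
For these, ``relatively compact'' means contained in a compact set.}
\end{defi}

For a pseudogroup, $1$-compactness says that $Y_0$ meets every orbit and
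that $Y_1$ generates $\cH|_{Y_0}$. This is compact generation. So we are
led to the following questions:
\begin{itemize}
\item Does compactness on all levels characterize realizability?
\item For Lie pseudogroups, does level one suffice, as Haefliger asked?
If not, does some finite level?
\end{itemize}
The first question is answered by

\begin{thm}\label{thm:main}
A pseudogroup is realizable if and only if it is equivalent to $\Hol(X)$
for a compact \'etale Lie homotopy type $X$.
\end{thm}

The same proof gives a sufficient condition in which no auxiliary $X$
appears.

\begin{thm}\label{thm:finite}
Let $\Gamma\subset G$ be a countable subgroup of finite cohomological
dimension. If its Lie pseudogroup is $n$-compact for every $n$, then it
is realizable.
\end{thm}

The answer to the second question is no. Let $F_d$ be the free group of
rank $d$.

\begin{thm}\label{thm:counter}
For every $n\geq1$, the simply connected Lie group
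$(SU(2)\times\R)^{n+1}$ has a dense subgroup isomorphic to
$(F_{n+1})^{n+1}$ whose Lie pseudogroup is $n$-compact but not
realizable.
\end{thm}

Thus $F_2\times F_2\subset SU(2)^2\times\R^2$ generates a minimal, real
analytic, compactly generated pseudogroup of isometries which is not
realizable. In Section \ref{sec:simple} we use two results on
$S$-arithmetic groups to show that $SL_n(\Z[1/p])\subset SL_n(\R)$,
$n\geq3$, is another example.

We adapt three tools from \cite{zhu}: the induction over collapsible
simplicial sets, the good charts of an \'etale stack, and the
equivalences defined by lifting simplices with given boundary. The closed
manifold is then obtained as the orbit space of a contracting embedding,
in the manner of Hopf and Kato manifolds \cite{kato}. This step is a
foliated relative of the results of Mather \cite{mather} and of Casson
and Gottlieb \cite{cg}. The groups in Theorem \ref{thm:counter} are
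modelled on those of Stallings and Bieri \cite{stallings,bieri}, and we
study them with the Morse theory of Bestvina and Brady \cite{bb}. The
obstruction which they violate is a dimension bound that goes back to
Ghys \cite{gh85,gh88}; we prove it in the form we need.

\section{\'Etale Lie homotopy types}

\subsection{Kan replacement}

In general one cannot force the Kan conditions on a simplicial manifold
by the usual fibrant replacement \cite{zhu2}. In the \'etale case Kan's
functor $\Ex^\infty$ does the job.

\begin{lemma}\label{lem:kan}
Every \'etale simplicial manifold $Z$ is an open simplicial submanifold
of an \'etale Lie homotopy type $X$ such that $X_0=Z_0$,
$\Hol(X)=\Hol(Z)$, and $|Z|\to|X|$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $S$ be a collapsible simplicial set, that is, one built from a point
by filling finitely many horns. We claim that $\hom(S,Z)$ is a manifold
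and that evaluation at each vertex is \'etale. As in
\cite[Lemma 2.1]{zhu}, we use induction on the dimension of $S$ and on
the number of horns. The horn $\Lambda[k,j]$ is collapsible of dimension
$k-1$. Hence $Z_k\to\hom(\Lambda[k,j],Z)$ is a map between manifolds
\'etale over $Z_0$, and so it is \'etale. If $S$ is obtained from $S'$ by
filling this horn, then
\[
\hom(S,Z)=\hom(S',Z)\times_{\hom(\Lambda[k,j],Z)}Z_k
\]
is a fibre product of \'etale maps. This proves the claim.

The barycentric subdivision $\Sd\Delta[k]$ is a cone, hence collapsible.
So $(\Ex Z)_k=\hom(\Sd\Delta[k],Z)$ defines an \'etale simplicial
manifold. The natural map $Z\to\Ex Z$ is injective and \'etale, hence an
open embedding. Let $X=\bigcup_j\Ex^jZ$. Its underlying simplicial set is
Kan and $|Z|\to|X|$ is a weak equivalence \cite[III.4]{gj}. Its horn maps
are \'etale by the claim, so $X$ is a Lie homotopy type. Finally
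$X_0=Z_0$, and an edge of $X$ is a zig-zag of edges of $Z$.
\end{proof}

\subsection{Stalks}\label{sec:stalks}

From now on we identify a pseudogroup with its \'etale groupoid of germs
$\cH\rightrightarrows T$. An \emph{$\cH$-sheaf} is a space \'etale over
$T$ with an action of $\cH$.

Let $X$ be an \'etale simplicial manifold, $T=X_0$ and $\cH=\Hol(X)$. Let
$\hat X_k$ be the space of tuples $(\sigma,h_0,\dots,h_k)$, where
$\sigma\in X_k$, the $h_i\in\cH$ go from a common source $t$ to the
vertices of $\sigma$, and $h_jh_i^{-1}$ is the germ defined by the edge
$(i,j)$ of $\sigma$. With the projection to $t$, this is a simplicial
$\cH$-sheaf $\hat X$. We write $X_t$ for its stalk at $t$.

The map $|X_t|\to|X|$ is a covering of the component of $t$. The space
$|X_t|$ is connected, because the edges generate $\cH$. For a window $Y$
we define $\hat Y$ and $Y_t$ by requiring $\sigma\in Y$. Then
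$|Y_t|\to|X_t|$ is the pull-back of $|Y|\to|X|$ along this covering.
Therefore
\begin{equation}\label{eq:stalk}
|Y|\to|X|\ \text{is $n$-connected}\iff
|Y_t|\to|X_t|\ \text{is $n$-connected for all }t.
\end{equation}
If $X$ is the nerve of $\cH$, then $X_t$ is the nerve of a pair groupoid
and is contractible. So $\cH$ is $n$-compact if and only if its nerve has
a window for which all $|Y_t|$ are $(n-1)$-connected.

\section{$\cH$-manifolds}

\begin{defi}
An \emph{$\cH$-space} is a metrizable space $P$ with a principal
$\cH$-bundle $\hat P\to P$. We denote its moment map by
$\delta:\hat P\to T$, and we call $P_t=\delta^{-1}(t)$ its \emph{fibres}.
A \emph{morphism} $P\to Q$ is a continuous equivariant map
$\hat P\to\hat Q$ over $T$; we use the same letter for the induced map of
the bases.

An \emph{$\cH$-manifold} is a manifold $N$ with a smooth principal
$\cH$-bundle for which $\delta$ is a submersion. It is \emph{flat} if it
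comes with a smooth map $a:N\to\R^m$ such that
$(a,\delta):\hat N\to\R^m\times T$ is \'etale.
\end{defi}

An $\cH$-manifold is foliated, and the components of its fibres are
coverings of the leaves. We use the following standard dictionary
\cite{h84}:
\begin{quote}
$\cH$ is realizable if and only if there is a closed $\cH$-manifold all
of whose fibres are nonempty and connected.
\end{quote}
Indeed, a foliation with complete transversal $T$ has the bundle of
holonomy classes of leafwise paths starting on $T$, whose fibres are the
holonomy coverings of the leaves. Conversely, the condition on the fibres
says that the leaves correspond bijectively to the orbits of $\cH$, and
that their holonomy groups are the full isotropy groups.

\subsection{Good charts}

The next lemma is a version of \cite[Lemma 3.3]{zhu} for compact sets,
applied to the \'etale stack $\R^m\times[T/\cH]$. Recall that a section
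of a sheaf over a compact subset of a metrizable space extends to a
neighborhood \cite[II.3.3.1]{godement}.

\begin{lemma}\label{lem:chart}
Let $K$ be an $\cH$-space whose base is a compact subset of $\R^m$. Then
$K$ embeds, as an $\cH$-space, in a flat $\cH$-manifold $N$ such that
$a|_K$ is the inclusion.
\end{lemma}

\begin{proof}
If $\hat K\to K$ has a section $s$, take $N=\R^m\times T$ and embed $K$
as the graph of $\delta s$. In general $K$ is a finite union of compact
sets of this kind. So it suffices to treat $K=A_1\cup A_2$, where the
$A_i$ are compact and already lie in manifolds $N_i$ as in the statement.

The space $(\hat N_1\times_{\R^m\times T}\hat N_2)/\cH$ is \'etale over
$N_1$ and over $N_2$. The bundle $\hat K$ gives a section of it over
$A_1\cap A_2\subset N_1$, which we extend to a neighborhood. This
extension is an \'etale morphism $\varphi$ to $N_2$, with $a\varphi=a$,
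which is the identity over $A_1\cap A_2$. Being injective on this compact
set, $\varphi$ is injective on an open neighborhood $O'$ of it. Choose an
open set $O\supset A_1\cap A_2$ with compact closure in $O'$.

Let $N_i^\epsilon$ be the $\epsilon$-neighborhood of $A_i$ in $N_i$ for
some metric. Glue $N_1^\epsilon$ and $N_2^\epsilon$, together with their
bundles, by identifying $x\in O\cap N_1^\epsilon$ with $\varphi(x)$
whenever $\varphi(x)\in N_2^\epsilon$. The result has all the required
properties once it is Hausdorff. This can fail only if there is an
$x\in\partial O\cap N_1^\epsilon$ with $\varphi(x)\in N_2^\epsilon$.

If that happened for arbitrarily small $\epsilon$, compactness would give
an $x\in\partial O\cap A_1$ with $\varphi(x)\in A_2$. Since
$a(x)=a(\varphi(x))$, these two would be the same point of $K$. Then
$x\in A_1\cap A_2\subset O$, a contradiction.
\end{proof}

\subsection{Equivalences and cocycles}

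Let $F$ be a simplicial $\cH$-sheaf and $P$ an $\cH$-space. By a section
of $F_k$ over $P'\subset P$ we mean a continuous equivariant map
$\hat P|_{P'}\to F_k$ over $T$. These are the sections of a sheaf on $P$
whose stalks are stalks of $F_k$.

\begin{defi}
An \emph{$F$-cocycle} on $P$ consists of a finite ordered open cover
$(P_\alpha)$ and, for each $J=\{\alpha_0<\dots<\alpha_k\}$, a section
$s_J$ of $F_k$ over $P_J=\bigcap_{\alpha\in J}P_\alpha$, such that
$d_is_J=s_{J\setminus\alpha_i}$ on $P_J$.
\end{defi}

Following \cite[Definition 6.2]{zhu}, we call $F\to F'$ an
\emph{equivalence up to level $n$} if the maps
\[
F_k\to\hom(\partial\Delta[k],F)\times_{\hom(\partial\Delta[k],F')}F'_k
\]
are surjective on stalks for $0\leq k\leq n$. We call it an
\emph{equivalence} if this holds for all $k$. The proof of the first part
of the next lemma is the usual refinement argument for spaces of finite
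dimension; compare \cite[\S7.2.3]{lurie}.

\begin{lemma}\label{lem:cocycle}
Let $P$ be a compact $\cH$-space.
\begin{enumerate}
\item Suppose that $P$ has covering dimension at most $n$ and that
$F\to F'$ is an equivalence up to level $n$. If $P$ carries an
$F'$-cocycle, then it carries an $F$-cocycle.
\item If $P$ lies in an $\cH$-manifold $N$ and carries an $F$-cocycle,
then so does an open neighborhood of $P$ in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\leq k\leq n$. Suppose we have an $F'$-cocycle $(s'_J)$ and
lifts $s_J$, compatible with faces, for all $J$ with at most $k$
elements. For $k=0$ this is the hypothesis. Choose compact sets
$Q_\alpha\subset P_\alpha$ whose interiors cover $P$. If $J$ has $k+1$
elements, then near each point of $Q_J$ there is a lift of $s'_J$ with
the prescribed faces. This holds at the point by assumption, and an
equality of germs persists nearby.

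Choose a finite open cover $(P'_\beta)$ in which any $n+2$ members have
empty intersection. By Lebesgue's lemma we can take the diameters so
small that each $P'_\beta$ lies in some $Q_{\pi(\beta)}$, and each
nonempty $P'_\beta\cap Q_J$ lies in the domain of one of the local lifts
of $s'_J$. Order the indices so that $\pi$ is monotone.

Pull back $(s'_J)$ and the lifts $s_J$ along $\pi$, using degeneracy maps
where $\pi$ is not injective. This provides lifts for all index sets with
at most $k$ elements, and for those with $k+1$ elements on which $\pi$ is
not injective. For the remaining index sets with $k+1$ elements we take a
local lift. This completes the induction step. After the step $k=n$ there
is nothing left to lift.

(2) With $Q_\alpha$ as above, extend each $s_J|_{Q_J}$ to a neighborhood
of $Q_J$ in $N$. The face identities hold on smaller neighborhoods. Let
$N_\alpha$ be the $\epsilon$-neighborhood of $Q_\alpha$. For small
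$\epsilon$, each intersection $N_J$ lies in the chosen neighborhood of
$Q_J$, and it is empty if $Q_J$ is.
\end{proof}

Cocycles produce morphisms in the following way. For an $\cH$-space $Q$,
let $\Sing Q$ be the simplicial $\cH$-sheaf whose $k$-simplices over an
open set $V\subset T$ are the continuous maps $V\times\Delta^k\to\hat Q$
over $T$. Given a $\Sing Q$-cocycle on $P$, choose a partition of unity
$(\lambda_\alpha)$ subordinate to its cover. For $\hat p\in\hat P$ over
$p$, put $J=\{\alpha:p\in P_\alpha\}$ and
\begin{equation}\label{eq:morphism}
r(\hat p)=s_J(\hat p)\big(\delta(\hat p),(\lambda_\alpha(p))_{\alpha\in J}\big).
\end{equation}
By the face identities, the same $J$ may be used at all nearby points.
Hence $r$ is continuous, and it is a morphism $P\to Q$.

\section{From foliations to compact Lie homotopy types}

\begin{thm}\label{thm:necessary}
The holonomy pseudogroup of a foliation on a closed manifold $M$ is
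equivalent to $\Hol(X)$ for a compact \'etale Lie homotopy type $X$.
\end{thm}

\begin{proof}
Fix a Riemannian metric on $M$, and let $B(x,\rho)$ denote open balls in
the leaves. The leaves have uniformly bounded geometry, so there is a
$\rho>0$ such that all balls of radius at most $4\rho$ are strongly
convex. Choose finitely many small transverse open discs $T'_\alpha$, and
relatively compact open discs $T_\alpha\subset T'_\alpha$, such that
\begin{itemize}
\item the balls $B(t,2\rho)$, $t\in T'_\alpha$, are the plaques of a
foliated chart $U'_\alpha$;
\item the sets $U_\alpha=\bigcup_{t\in T_\alpha}B(t,\rho)$ cover $M$.
\end{itemize}

Let $J=\{\alpha_0<\dots<\alpha_k\}$. By convexity, the leaves of the
intersection $U'_J$ are the nonempty intersections of $k+1$ plaques, one
from each chart. The space of these leaves is \'etale over each
$T'_{\alpha_i}$. It is Hausdorff because it injects continuously into
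$\prod_iT'_{\alpha_i}$. Let $Y'_k$ be the disjoint union of these
manifolds over all $J$ with $k+1$ elements. Forgetting a plaque defines
\'etale face maps.

Let $Y_k\subset Y'_k$ be the union of the images of the sets $U_J$. It is
open and relatively compact, and it is empty for large $k$. The complexes
$|Y|$ and $|Y'|$ are the nerves of two covers of the disjoint union of
the leaves by convex balls, and the inclusion is a refinement map. By the
nerve theorem it is a weak equivalence.

Now add degenerate simplices freely to $Y'$, and apply Lemma
\ref{lem:kan}. We obtain an \'etale Lie homotopy type $X$ in which $Y$ is
a window with $|Y|\simeq|X|$. The pseudogroup $\Hol(X)$ is generated by
the transverse changes of coordinates of the charts $U'_\alpha$, so it is
the holonomy pseudogroup.
\end{proof}

\section{From compact Lie homotopy types to foliations}

\begin{thm}\label{thm:sufficient}
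If $X$ is a compact \'etale Lie homotopy type, then $\Hol(X)$ is
realizable.
\end{thm}

Together with Theorem \ref{thm:necessary}, this gives Theorem
\ref{thm:main}. The proof passes through the following notion.

\begin{defi}
A \emph{compression} of an $\cH$-manifold $N$ is a morphism $r:N\to N$
for which there is a compact set $K\subset N$ such that, for every
$t\in T$, the set $r(N_t)$ is nonempty and lies in a single path
component of $K_t$.
\end{defi}

\subsection{The construction of the closed manifold}

\begin{prop}\label{prop:wrap}
If some $\cH$-manifold has a compression, then $\cH$ is realizable.
\end{prop}

We prove this by two lemmas. We write $D^k$ for the open unit ball in
$\R^k$.

\begin{lemma}\label{lem:embed}
If some $\cH$-manifold has a compression, then there are an
$\cH$-manifold $V$ and a smooth morphism $e_0:V\to V$ such that
\begin{enumerate}
\item $e_0$ is an open embedding with relatively compact image;
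\item each $e_0(V_t)$ is nonempty and lies in a single component of
$V_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$, $r$ and $K$ be given. We may assume that $N$ is flat. Indeed,
embed $N$ in $\R^m$ and let $\nu\subset N\times\R^m$ be the orthogonal
complement of the tangent bundle of the leaves. The map
$(x,v)\mapsto x+v$ is \'etale along the leaves of $\nu$ near the zero
section. Replace $N$ by a neighborhood of the zero section, and compose
$r$ with the projection.

In a flat $\cH$-manifold, for $w\in\R^m$ small, let $x+w$ be the endpoint
of the path in the leaf of $x$ which starts at $x$ and lifts the segment
from $a(x)$ to $a(x)+w$. Such paths lift to the fibres. So
$(x,w)\mapsto x+w$ is a smooth morphism, defined near $N\times\{0\}$ in
$N\times\R^m$.

Let $N_1$ be a relatively compact open neighborhood of $K$. Choose a
smooth map $b:N\to\R^m$ uniformly close to $a\circ r$, and put
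\[
r'(x)=r(x)+\big(b(x)-a(r(x))\big).
\]
This morphism is smooth, because its composition with the \'etale map
$(a,\delta)$ is $(b,\delta)$. If $b$ is close enough, the paths from
$r(x)$ to $r'(x)$ stay in $N_1$. Then $r'(N_t)$ lies in a single
component of $(N_1)_t$.

Choose $k>\dim N$ and an embedding $j:N\to D^k$. Then $\iota=(r',j)$ is
an injective morphism from $N$ to the flat $\cH$-manifold $N\times\R^k$.
Its differential along the leaves is an injective map of trivial bundles
$\R^m\to\R^{m+k}$ over $N$. The orthogonal complement of the image is
stably trivial of rank $k>\dim N$, hence trivial. Let
$\Phi_x:\R^k\to\R^{m+k}$ be a smooth trivialization of it, and define
\[
E(x,v)=\iota(x)+\Phi_x(v)
\]
near $N\times\{0\}$. At the points of $N\times\{0\}$, the morphism $E$ is
\'etale along the leaves, and therefore \'etale. It is also injective on
$N\times\{0\}$. So for small $\epsilon$ it is an open embedding near the
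compact set $\overline{N_1}\times\epsilon\overline{D^k}$, and it maps
this set into $N_1\times D^k$.

Put $V=N_1\times D^k$ and $e_0(x,v)=E(x,\epsilon v)$. Then (1) holds.
Shrinking $v$ to $0$ joins $e_0(x,v)$ to $\iota(x)$ within a fibre of
$V$, which gives (2).
\end{proof}

\begin{lemma}
Given $V$ and $e_0$ as in Lemma \ref{lem:embed}, there is a closed
$\cH$-manifold with nonempty connected fibres.
\end{lemma}

\begin{proof}
Put $U=V\times D^2$ and $e(x,z)=(e_0(x),z/2)$. Let $L\subset U$ be the
compact closure of $e(U)$. The set
\[
A=\bigcap_{i\geq0}e^i(U)=\bigcap_{i\geq0}e^i(L)
\]
is compact, satisfies $e(A)=A$, and lies in $V\times\{0\}$. Let
$U_\infty$ be the direct limit of $U\xrightarrow{e}U\xrightarrow{e}\cdots$.
As an increasing union of open copies of $U$, it is a Hausdorff
$\cH$-manifold. The map $e$ extends to an automorphism of it, and
$U_\infty=\bigcup_ie^{-i}(U)$.

Let $\Z$ act on $U_\infty\setminus A$ through $e$. A compact subset $C$
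of $U_\infty\setminus A$ lies in $e^{-i}(U)\setminus e^i(L)$ for some
$i$. Then $e^l(C)\cap C=\emptyset$ for all $l>2i$. So the action is free
and proper. Every orbit meets $e(U)\setminus e^2(U)$, which is contained
in the compact subset $L\setminus e^2(U)$ of $U_\infty\setminus A$.
Therefore
\[
M=(U_\infty\setminus A)/\Z
\]
is a closed manifold. Since $e$ is an automorphism of the principal
bundle which preserves $\delta$, the quotient $M$ is an $\cH$-manifold.

Its fibre $M_t$ is the image of $U_t\setminus A_t$. Let $U_t^0$ be the
component of $U_t$ which contains $e(U_t)$. As $x$ and $e(x)$ have the
same image, $M_t$ is already the image of $U_t^0\setminus A_t$. Now
$U_t^0=V_t^0\times D^2$ for a component $V_t^0$ of $V_t$. So
$U_t^0\setminus A_t$ contains the dense connected subset
$V_t^0\times(D^2\setminus\{0\})$. Hence $M_t$ is nonempty and connected.
\end{proof}

\begin{remark}
Let $\cH$ be generated by $x\mapsto x/2$ on $\R$. We may take $V=(-1,1)$
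and $e_0(x)=x/2$. Then $M$ is the Hopf manifold $S^2\times S^1$, foliated
by the images of the planes $x=\text{const}$. Note that the construction
never needs a boundary transverse to the foliation.
\end{remark}

\subsection{The $\cH$-space of a window}\label{sec:window}

Let $Y$ be a window in an \'etale simplicial manifold $X$ with Hausdorff
levels, and let $\cH=\Hol(X)$. The closure $C$ of $Y$ is compact and
closed under faces. Glue the spaces $C_k\times\Delta^k$ by the face maps,
this time keeping the topology of $C_k$. We obtain a compact Hausdorff
space $K$.

The space $K$ embeds in a Euclidean space, by induction on its skeleta.
Extend an embedding of the $(k-1)$-skeleton continuously to the
$k$-skeleton. Then add the coordinates
$[\sigma,u]\mapsto u_0\cdots u_k\cdot(1,u,\sigma)$, extended by zero,
where $X_k$ is viewed inside some $\R^l$. The resulting map is injective.
In particular $K$ has finite covering dimension.

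Next we make $K$ an $\cH$-space. Using the barycentric subdivision, write
$u\in\Delta^k$ as $\sum_i\mu_i(u)\,b_{f_i}$, where $b_{f_i}$ is the
barycenter of a face $f_i$ of dimension $i$ and these faces are nested.
The $\mu_i$ are continuous functions on $K$. On $\Delta^k$, the face
$f_i$ is uniquely determined and locally constant where $\mu_i>0$. Cover
$K$ by the open sets $K_i=\{\mu_i>0\}$. For $J=\{i_0<\dots<i_l\}$, define
$c_J:K_J\to X_l$ by restricting $\sigma$ to the vertices
\[
\max f_{i_0}\leq\dots\leq\max f_{i_l}.
\]
These maps are well defined, continuous and compatible with faces. The
germs of the edges $c_{\{i,j\}}$ are therefore the transition functions
of a principal $\cH$-bundle $\hat K$, and the $c_J$ become an
$\hat X$-cocycle on $K$.

We also have continuous equivariant maps over $T$,
\begin{equation}\label{eq:cells}
\hat Y_k\times\Delta^k\to\hat K,
\end{equation}
compatible with faces. In the trivialization over $K_i$ they send
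$((\sigma,h_0,\dots,h_k),u)$ to $([\sigma,u],h_{\max f_i})$.

Let $SY$ be the simplicial $\cH$-sheaf associated with the presheaf
$V\mapsto\Sing|\hat Y(V)|$. Here $\hat Y(V)$ is the set of sections over
$V$, and $\Sing$ is the ordinary singular complex. Define $SX$ in the
same way. A singular simplex lies in a finite subcomplex, so the stalks
of these sheaves are $\Sing|Y_t|$ and $\Sing|X_t|$. There are natural
maps
\[
\hat X\to SX\leftarrow SY\to\Sing K,
\]
the last one being induced by \eqref{eq:cells}. Formula
\eqref{eq:morphism} now gives

\begin{lemma}\label{lem:toK}
If an $\cH$-space $P$ carries an $SY$-cocycle, then there is a morphism
$P\to K$ which sends each $P_t$ into the image of the continuous map
$|Y_t|\to K_t$.\qed
\end{lemma}

\subsection{Proof that compactness gives a compression}

\begin{proof}[Proof of Theorem \ref{thm:sufficient}]
Let $Y$ be a window with $|Y|\simeq|X|$, and let $K$ be as above. By
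\eqref{eq:stalk}, each $|Y_t|\to|X_t|$ is a weak equivalence. In
particular $|Y_t|$ is nonempty and connected. Consider the simplicial
$\cH$-sheaf
\[
F=\hat X\times_{SX}(SX)^{\Delta[1]}\times_{SX}SY.
\]
On stalks, $F\to\hat X$ is a pull-back of the mapping path fibration of
$\Sing|Y_t|\to\Sing|X_t|$, which is a weak equivalence of Kan complexes.
So it is a trivial Kan fibration on stalks, that is, an equivalence.

The space $K$ has finite dimension and carries an $\hat X$-cocycle. By
Lemma \ref{lem:cocycle}(1) it carries an $F$-cocycle, and hence an
$SY$-cocycle. By Lemma \ref{lem:chart}, $K$ lies in an $\cH$-manifold
$N$. By Lemma \ref{lem:cocycle}(2), we may shrink $N$ around $K$ so that
$N$ carries an $SY$-cocycle as well. Lemma \ref{lem:toK} then gives a
morphism $r:N\to K\subset N$. Since each $|Y_t|$ is nonempty and
connected, $r$ is a compression. Proposition \ref{prop:wrap} finishes the
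proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The group $\Gamma$ has a countable, locally finite classifying complex of
finite dimension. Thickening it in a Euclidean space, we find a
contractible manifold $E$ on which $\Gamma$ acts freely and properly. The
Lie pseudogroup is $\cH=\Gamma\ltimes G$, and
$N=\Gamma\backslash(E\times G)$ is an $\cH$-manifold with
$\hat N=E\times G$. Let $n=\max(\dim N,1)$. Choose a window $Y$ in the
nerve of $\cH$ such that all $|Y_t|$ are $(n-1)$-connected, and form $K$
as in Section \ref{sec:window}.

Let $*$ be the terminal simplicial $\cH$-sheaf. Every $\cH$-space carries
a $*$-cocycle. Since $E$ is contractible, $\Sing N\to *$ is an
equivalence. So Lemma \ref{lem:cocycle}(1) and \eqref{eq:morphism} give a
morphism $\kappa:K\to N$.

Let $P$ be a compact neighborhood of $\kappa(K)$ in $N$. It has dimension
at most $n$, and $SY\to *$ is an equivalence up to level $n$. So $P$
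carries an $SY$-cocycle, and Lemma \ref{lem:toK} gives a morphism
$P\to K$. Its composition with $\kappa$ is a compression of the interior
of $P$, and Proposition \ref{prop:wrap} applies.
\end{proof}

\section{Lie pseudogroups which are not realizable}

In this section we prove Theorem \ref{thm:counter}.

\subsection{The obstruction}

Let $G$ be a connected Lie group, and let $Z$ be its quotient by a
maximal compact subgroup. This subgroup is connected, and $Z$ is
diffeomorphic to $\R^d$ for some $d$. We give $Z$ a $G$-invariant
Riemannian metric.

\begin{prop}[compare \cite{gh85,gh88}]\label{prop:obstruction}
Suppose that $\Gamma\subset G$ acts freely on a contractible simplicial
complex $B$ of dimension at most $d$. If the Lie pseudogroup of $\Gamma$
is realizable, then $\Gamma$ is discrete.
\end{prop}

\begin{proof}
A realization is a closed manifold $M$, a $\Gamma$-covering
$\hat M\to M$, and an equivariant submersion $\hat M\to G$ with nonempty
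connected fibres. The composition $p:\hat M\to Z$ also has nonempty
connected fibres. It is a Riemannian submersion for a suitable
$\Gamma$-invariant metric on $\hat M$, which is complete because $M$ is
compact. So $p$ is a fibre bundle. Since $Z$ is contractible, $p$ has
sections, and any two of them are homotopic through sections.

Choose an equivariant map $\psi:\hat M\to B$. Its image lies in a
cocompact, hence locally finite, invariant subcomplex $B_0$. Choose also
an equivariant map $f:B_0\to Z$. The maps $f\psi$ and $p$ are
equivariantly homotopic. The tracks of the homotopy have bounded
diameter, because $M$ is compact. Hence, for every section $s$ of $p$,
the map $f\psi s:Z\to Z$ is at bounded distance from the identity and
properly homotopic to it. The bound does not depend on $s$.

In particular $\psi s$ is proper, and we obtain a class in locally finite
homology,
\[
z=(\psi s)_*[Z]\in H_d^{\mathrm{lf}}(B_0).
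\]
As there are no $(d+1)$-simplices, $z$ is an actual simplicial cycle. A
homotopy of sections gives a proper homotopy of the maps $\psi s$, so $z$
does not depend on $s$. Comparing $s$ with $\gamma s\gamma^{-1}$, we see
that $z$ is $\Gamma$-invariant.

Let $B_s$ be the smallest subcomplex containing $\psi s(Z)$. It supports
$z$. The map $f$ is proper on $B_s$. Indeed, the $f$-images of the
simplices have bounded diameter, $f\psi s$ is proper, and the image under
$\psi s$ of a compact set meets only finitely many simplices. So we can
push $z$ forward from $B_s$, and $f_*z=[Z]\neq0$. Thus $z\neq0$.

By invariance, $B_s$ contains a whole orbit $\Gamma x$. Since $f$ is
proper on $B_s$, each compact subset of $Z$ contains $\gamma f(x)$ for
only finitely many $\gamma$. So $\Gamma$ is discrete.
\end{proof}

\subsection{The construction of $\Gamma$}

Let $d=n+1\geq2$. Let $F_d$ be free on $x_1,\dots,x_d$, with
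abelianization map $\mathrm{ab}:F_d\to\Z^d$. Fix an injective
homomorphism $\rho:F_d\to SU(2)$. Put $\theta_1=\sqrt2$ and $\theta_i=1$
for $i\geq2$. We embed $\Gamma=(F_d)^d$ in $G=SU(2)^d\times\R^d$ by
\[
w=(w_1,\dots,w_d)\mapsto\big(\rho(w_1),\dots,\rho(w_d),\chi(w)\big),
\qquad \chi(w)=\sum_i\theta_i\,\mathrm{ab}(w_i).
\]

The proper closed subgroups of $SU(2)$ are virtually abelian. So the
commutator subgroup of $\Gamma$ is dense in $SU(2)^d\times\{0\}$. Since
$\chi(\Gamma)=(\Z+\sqrt2\,\Z)^d$ is dense in $\R^d$, the group $\Gamma$
is dense in $G$.

Consider the Cayley tree of $F_d$, with oriented edges from $w$ to
$x_jw$. Let $B$ be the product of $d$ copies of it. This is a
contractible cube complex of dimension $d$ with vertex set $\Gamma$, on
which $\Gamma$ acts freely by right translations. The orientations
partially order the vertices of each cube, and the chains form an
invariant triangulation of $B$. By Proposition \ref{prop:obstruction},
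the Lie pseudogroup of $\Gamma$ is not realizable.

\subsection{Proof that the pseudogroup is $n$-compact}

Let $c=1/(2\sqrt d)$, and let $e_1,\dots,e_d$ be the standard basis of
$\R^d$. Choose a positive integer multiple $R$ of $c$ with the following
property. If $\|z\|\geq R$ and $j$ is an index for which $|z_j|$ is
maximal, then
\begin{equation}\label{eq:descend}
\|z'-\theta_i\sgn(z_j)e_j\|\leq\|z'\|-c
\qquad\text{for all $i$ and all $z'$ with }\|z'-z\|\leq2d.
\end{equation}
Every large multiple will do, because $|z_j|\geq\|z\|/\sqrt d$ and
$\theta_i\geq1$.

\begin{lemma}\label{lem:morse}
For $y\in\R^d$, let $B_y\subset B$ be the union of the cubes all of whose
vertices $\gamma$ satisfy $\|\chi(\gamma)+y\|<R$. Then $B_y$ is
$(n-1)$-connected.
\end{lemma}

\begin{proof}
Put $h(\gamma)=\lfloor\|\chi(\gamma)+y\|/c\rfloor$. Well-order the
vertices so that $h$ is nondecreasing. The vertices of $B_y$ form an
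initial segment. We add the other vertices $v$ one at a time, each with
all the cubes in which it is the last vertex. This attaches a cone on the
\emph{descending link} $\Lambda$ of $v$, which is the part of the link
given by these cubes. We will show that $\Lambda$ is $(n-1)$-connected.
Then $B_y\to B$ is $n$-connected by transfinite induction, and the lemma
follows because $B$ is contractible.

The link of $v$ is a join of $d$ finite sets, one for each tree. Let
$z=\chi(v)+y$, and choose $j$ with $|z_j|$ maximal. Let $\varepsilon_i$
be the edge at $v$ in the $i$-th tree along which $\chi$ changes by
$-\theta_i\sgn(z_j)e_j$. Suppose that $\sigma$ is a simplex of $\Lambda$,
possibly empty, which does not use the $i$-th tree. We claim that
$\sigma\cup\{\varepsilon_i\}$ lies in $\Lambda$. Indeed, each new vertex
$u'$ of the larger cube is obtained from a vertex $u$ of the old cube by
a step parallel to $\varepsilon_i$. By \eqref{eq:descend} we have
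$h(u')<h(u)\leq h(v)$, so $u'$ comes before $v$.

Hence $\Lambda$ is the union of the $n$-simplices
\[
\bar\tau=\tau\cup\{\varepsilon_i:\tau\text{ does not use the $i$-th tree}\},
\]
where $\tau$ runs over the simplices of $\Lambda$ which contain no
$\varepsilon_i$. Start with $\tau=\emptyset$, and add the other
$\bar\tau$ in order of increasing dimension of $\tau$. Then $\bar\tau$
meets the earlier simplices in the join
$\partial\tau*(\bar\tau\setminus\tau)$. This join is contractible if
$\tau\neq\bar\tau$, and it is the boundary of $\bar\tau$ otherwise. So
$\Lambda$ is homotopy equivalent to a (possibly trivial) wedge of
$n$-spheres.
\end{proof}

A $k$-simplex in the nerve of $\Gamma\ltimes G$ is a $(k+1)$-tuple of
points in one orbit. Let $U=SU(2)^d\times\{y:\|y\|<R\}$. Let $Y_k$
consist of the tuples $(\gamma_0t,\dots,\gamma_kt)$, where $t\in G$ and
$\gamma_0<\dots<\gamma_k$ is a chain in a cube of $B$ all of whose
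vertices $\gamma$ satisfy $\gamma t\in U$.

The set $Y$ is open and closed under faces. It is relatively compact,
because $U$ is, $k\leq d$, and only finitely many quotients
$\gamma_i\gamma_0^{-1}$ occur. So $Y$ is a window. By right invariance,
$|Y_t|$ is the triangulated complex $B_y$, where $y$ is the
$\R^d$-component of $t$. By Lemma \ref{lem:morse} and Section
\ref{sec:stalks}, the pseudogroup is $n$-compact. This completes the
proof of Theorem \ref{thm:counter}.

\section{Comments on simple Lie groups}\label{sec:simple}

The compact factor in Theorem \ref{thm:counter} serves only to make the
action of $\Gamma$ faithful. Haefliger's question has a negative answer
in noncompact simple Lie groups as well. Let $p$ be a prime, $n\geq3$,
$G=SL_n(\R)$ and $\Gamma=SL_n(\Z[1/p])$. This subgroup is dense. We use
two known results.
\begin{itemize}
\item (Borel and Serre \cite{bs}.) A torsion-free subgroup of finite
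index in $\Gamma$ has cohomological dimension $n(n+1)/2-1$.
\item (Hartnick and Witzel \cite{hw}.) For a compact symmetric
neighborhood $W$ of the identity in $G$, the approximate group
$\Gamma\cap W$ is of type $F_{n-2}$. In particular it is coarsely
connected: there is a finite set $S\subset\Gamma$ such that any two
elements of $\Gamma\cap W$ are joined by a sequence $(\gamma_i)$ in
$\Gamma\cap W$ with $\gamma_{i+1}\gamma_i^{-1}\in S$.
\end{itemize}

\begin{prop}
For $n\geq3$, the Lie pseudogroup of $SL_n(\Z[1/p])\subset SL_n(\R)$ is
compactly generated but not realizable.
\end{prop}

\begin{proof}
Let $U\subset G$ be nonempty, open and relatively compact. By density it
meets every orbit. Choose $W\supset UU^{-1}$, and let $S$ be as above.
There is a finite set $A\subset\Gamma$, containing $1$, such that each
point of $W\overline U$ is moved into $U$ by an element of $A$.

If $t$ and $\gamma t$ lie in $U$, then $\gamma\in W$. Join $1=\gamma_0$
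to $\gamma=\gamma_k$ by a sequence as above. Choose $a_i\in A$ with
$a_i\gamma_it\in U$ and $a_0=a_k=1$. The successive points $a_i\gamma_it$
differ by elements of $ASA^{-1}$. So the restrictions of these finitely
many translations generate the pseudogroup on $U$, and it is compactly
generated.

A realization of $\Gamma$ would give, on a finite covering, a realization
of a torsion-free subgroup $\Gamma'$ of finite index. The cohomological
dimension of $\Gamma'$ equals $\dim SL_n(\R)/SO(n)$, which is at least
$3$. By the Eilenberg--Ganea theorem, $\Gamma'$ acts freely on a
contractible simplicial complex of that dimension. Since $\Gamma'$ is not
discrete, this contradicts Proposition \ref{prop:obstruction}.
\end{proof}

\end{document}
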